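\documentclass[twoside]{amsart}

\usepackage{amsmath, amsthm, amssymb}
\usepackage[colorlinks=true, citecolor=blue]{hyperref}

\newtheorem*{bws}{Theorem BWS}
\newtheorem*{horm}{Theorem H}
\newtheorem*{skoda}{Theorem Sk}
\newtheorem*{bbw}{Theorem BBW}
\newtheorem{thm}{Theorem}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{df}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\poly}{\mathcal{P}}
\newcommand{\lel}{\mathcal{L}}
\newcommand{\cp}{\textnormal{cap}}
\newcommand{\dist}{\textnormal{dist}}
\newcommand{\db}{\bar\partial}

\begin{document}

\title[Rational Approximation in $\C^d$]{The $\rho^2$-Theorem and Best Rational Approximation in Several Complex Variables}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
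Let $K\subset\C^d$ be a compact set whose extremal function $V$ is H\"older continuous. Functions holomorphic in $D=\{V<\log R\}$ are approximated on $K$ by polynomials of degree $n$ at the rate $R^{-n}$. We prove that for almost every such function, with respect to any of a wide class of Gaussian measures, the exact $n$-th root rate of best rational approximation is $R^{-2^{1/d}n}$, in the uniform norm and in $L^2$. If $D$ is connected, the polar divisors of all approximants with this rate, best approximants included, distribute according to the current $dd^c\max(V,\log R)$, and the approximants overconverge in $D$ at a rate that we determine. Some functions have to be excluded: we show that Gonchar's conjecture, a theorem when $d=1$, is false for every $d\geq2$.
\end{abstract}

\subjclass[2020]{41A20, 41A25, 32E30, 32U35}

\keywords{rational approximation, several complex variables, distribution of poles, Pad\'e matrices, pluripotential theory.}

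\maketitle

\section*{List of Symbols}

\begin{flushleft}
\begin{tabular}{p{2.4cm} l}
{\bf Sets}: & \\
$K$, $V$ & compact set in $\C^d$ and its extremal function\\
$K_t$, $D_t$, $D$ & $\{V\leq t\}$, $\{V<t\}$, and $D_L$\\
$|E|$ & volume of $E$, or its cardinality if $E$ is finite\\
{\bf Spaces}: & \\
$\poly_n$, $N_n$ & polynomials of total degree at most $n$, and $\dim\poly_n\sim n^d/d!$\\
$\lel$ & plurisubharmonic functions $u\leq\log^+|z|+O(1)$ on $\C^d$\\
$A^2(\Omega)$ & square integrable holomorphic functions on $\Omega$\\
{\bf Norms}: & \\
$\|\cdot\|_E$, $\|\cdot\|_{2,E}$ & supremum norm and Lebesgue $L^2$-norm on $E$\\
$\|(p,q)\|_D$ & $\max\{\|p\|_D,\|q\|_D\}$\\
{\bf Constants}: & \\
$\theta$, $L$ & $2^{1/d}$ and $\log R$\\
$C$, $c$ & positive constants, independent of the large parameter\\
\end{tabular}
\end{flushleft}

\section{Introduction}

In one complex variable it is well understood what an approximant gains from having free poles. Where polynomials of degree $n$ converge like $R^{-n}$, rational functions can be expected to converge like $R^{-2n}$. That they always do so along a subsequence was conjectured by Gonchar and proved by Parf\"enov \cite{Par} and Prokhorov \cite{Pro}. For functions with branch points, the work of Stahl \cite{St} and of Gonchar and Rakhmanov \cite{GR} shows that the doubled exponent, computed in an extremal domain, is the exact rate. This is known as the $\rho^2$-theorem, see \cite{Rakh,Tref}. Baratchart, Stahl, and Yattselev then located the poles. They proved that the poles of best $L^2$-approximants follow an equilibrium distribution \cite{BSY1}, and later that the same is true of all approximants with the optimal $n$-th root rate \cite{BSY2}. Poles of Pad\'e approximants to random series are studied in \cite{DV}.

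In several variables the polynomial half of this picture is due to Siciak \cite{Sic}. The rational theory has dealt mainly with faster than geometric convergence \cite{Gon,Sad,Blo}, \cite[Sec.~11]{Lev}, with Pad\'e approximants to meromorphic functions \cite{CL}, and with functions that are singular on the set of approximation \cite{BHH}. Multivariate rational approximants are now computed in practice \cite{Aus,BG}. Yet we know of no counterpart of the $\rho^2$-theorem in $\C^d$, and of no result on the distribution of the poles of best approximants.

A count of parameters suggests the answer. A rational function of degree $n$ has about $2n^d/d!$ coefficients, as many as a polynomial of degree $2^{1/d}n$. This count already underlies the Pad\'e approximants of \cite{Gon,Blo}. There are three obstacles to turning it into a theorem. The tools used when $d=1$, the Adamyan--Arov--Krein theory and non-Hermitian orthogonality, are not available. The linear systems that define multivariate Pad\'e approximants can be rank deficient even for generic data \cite{CNOS}. Most seriously, a spurious pole is now a hypersurface, and there are no partial fractions with which to remove it.

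We show that the count is wrong for some functions and right for almost all. When $d\geq2$, there are functions for which free poles give no gain along any subsequence (Theorem~\ref{thm:counter}). On the other hand, an arbitrarily small random perturbation of any bounded holomorphic function has the exact exponent $2^{1/d}$ (Theorem~\ref{thm:rate}). For such functions we also find the limit distribution of the poles, and the $n$-th root asymptotics of the error, of every optimal sequence of approximants (Theorem~\ref{thm:poles}). These are the conclusions of \cite{BSY1,BSY2}, in all dimensions, for typical functions in place of functions with branch points. The rate for an individual algebraic function of several variables is not determined here.

Sections~\ref{sec:rate} and~\ref{sec:poles} contain the main statements. They rest on Theorem~\ref{thm:lin} in Section~\ref{sec:lin}, which describes the linear forms $qf-p$. Its proof has three steps. First, the Pad\'e matrices that fail to be onto form a variety of arbitrarily large codimension (Proposition~\ref{prop:pade}). Second, this algebraic fact forces a random Pad\'e matrix to regularize whatever matrix it is added to (Proposition~\ref{prop:pencil}). It is this step that rules out spurious poles. Third, the estimate is carried over to $K$ by expanding in powers of $d$ suitable polynomials, in the spirit of the special polyhedra of Bishop and Nivoche \cite{Bis,Niv}. All proofs are in Section~\ref{sec:proofs}, and the facts we need from pluripotential theory are collected in Section~\ref{sec:pt}.

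\section{Rational Approximation in $\C^d$}
\label{sec:rate}

Let $K\subset\C^d$, $d\geq1$, be compact, with extremal function
\[
V(z):=\sup\left\{\tfrac1n\log|P(z)|:~n\geq1,~P\in\poly_n,~\|P\|_K\leq1\right\}.
\]
We assume throughout that $V$ is finite and that, for some $\kappa\in(0,1]$,
\begin{equation}
\label{eq:holder}
|V(z)-V(w)|\leq C|z-w|^\kappa,\qquad z,w\in\C^d.
\end{equation}
This holds for convex bodies in $\R^d$ or $\C^d$, and for compact subanalytic subsets of either space that are the closure of their interior \cite{PP}. Fix $R>1$ and put
\[
L:=\log R,\qquad D:=\{V<L\},\qquad \theta:=2^{1/d}.
\]
The Bernstein--Walsh--Siciak theorem \cite{Sic,Lev} singles out $D$ as the natural domain of holomorphy for approximation on $K$.

\begin{bws}
A function $f$ on $K$ extends holomorphically to $D$ if and only if $\limsup_{n\to\infty}\inf_{P\in\poly_n}\|f-P\|_K^{1/n}\leq1/R$.
\end{bws}

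A probability measure $\mu$ on $K$ is called \emph{Bernstein--Markov} if $\|P\|_K\leq e^{o(n)}\|P\|_{L^2(\mu)}$ uniformly in $P\in\poly_n$. Normalized Lebesgue measure on a cube is an example. We study the errors
\begin{align*}
\rho_{n,\infty}(f)&:=\inf\left\{\|f-p/q\|_K:~p,q\in\poly_n,~q\neq0\text{ on }K\right\},\\
\rho_{n,2}(f,\mu)&:=\inf\left\{\|f-p/q\|_{L^2(\mu)}:~p,q\in\poly_n,~q\neq0~\mu\text{-a.e.}\right\}.
\end{align*}
When $d=1$, the Parf\"enov--Prokhorov theorem gives $\liminf\rho_{n,\infty}^{1/n}(f)\leq R^{-2}$ for every $f$ holomorphic in $D$. Nothing of this kind survives in higher dimension.

\begin{thm}
\label{thm:counter}
Let $d\geq2$ and let $K$ be the closed unit ball of a norm on $\C^d$. There is a function $f$, holomorphic in $D$ and continuous on $\overline D$, such that $\lim_{n\to\infty}\rho_{n,\infty}^{1/n}(f)=1/R$.
\end{thm}

We therefore turn to typical functions. A \emph{standard Gaussian} is a complex random variable with density $\pi^{-1}e^{-|z|^2}$, or a vector of independent such variables.

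\begin{df}
\label{df:gauss}
Let $H$ be a Hilbert space of holomorphic functions on $D$, with continuous point evaluations and orthonormal basis $\{e_j\}$, that contains the polynomials. Let $f_0$ be holomorphic in $D$ and let $c_j$ be independent standard Gaussians. We call $f=f_0+\sum_jc_je_j$ an admissible Gaussian function if, for some $C$,
\begin{itemize}
\item[(i)] $\E|f(z)|^2\leq C(L-V(z))^{-C}$ for $z\in D$;
\item[(ii)] $\|P\|_H\leq Cn^C\|P\|_D$ for $P\in\poly_n$, $n\geq1$.
\end{itemize}
\end{df}

The series converges almost surely, locally uniformly in $D$. Here are three examples; the last two use \eqref{eq:dist} and \eqref{eq:nikol}.
\begin{itemize}
\item The power series $\sum_\alpha c_\alpha z^\alpha$, where $D$ is the unit polydisk and $K=R^{-1}\overline D$.
\item For any $K$, the Gaussian function of the Bergman space $H=A^2(D)$.
\item For any $K$, any bounded holomorphic $f_0$ and any $\epsilon>0$, the function $f_0+\epsilon\sum_jc_jj^{-A}\pi_j$. Here $\pi_1,\pi_2,\ldots$ are the orthonormal polynomials of $L^2(D)$, listed by degree, and $A$ is so large that the series almost surely converges uniformly on $\overline D$.
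\end{itemize}
In the last example the law of the perturbation does not depend on $f_0$. This is the usual meaning of ``almost every'' in a Banach space \cite{HSY}, so what follows applies to almost every bounded holomorphic function on $D$.

\begin{thm}
\label{thm:rate}
Let $f$ be an admissible Gaussian function. Almost surely, for every Bernstein--Markov measure $\mu$ on $K$,
\begin{equation}
\label{eq:rate}
\lim_{n\to\infty}\rho_{n,\infty}^{1/n}(f)=\lim_{n\to\infty}\rho_{n,2}^{1/n}(f,\mu)=R^{-2^{1/d}}.
\end{equation}
\end{thm}

In terms of the relative capacity (Section~\ref{ss:cap}), the limit is
\[
\exp\left\{-\left(2/\cp(K,D)\right)^{1/d}\right\},
\]
which for $d=1$ is the constant of the $\rho^2$-theorem. When $d\geq2$, this formula cannot hold for arbitrary condensers. Indeed, approximate $\sum c_\alpha z^\alpha$, holomorphic in the unit bidisk, on the bidisk with radii $e^{-s}$ and $e^{-t}$. The capacity is $1/(st)$. Restriction to the first axis and the case $d=1$ of \eqref{eq:rate} show that the $n$-th root of the error has lower limit at least $e^{-2s}$, which exceeds $e^{-\sqrt{2st}}$ when $t>2s$.

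\section{Poles of Optimal Approximants}
\label{sec:poles}

Following \cite{BSY2}, we call a sequence $r_n=p_n/q_n$, $p_n,q_n\in\poly_n$, \emph{$n$-th root optimal} if $\limsup\|f-r_n\|^{1/n}\leq R^{-\theta}$. The norm may be the uniform one on $K$ or that of $L^2(\mu)$ for a Bernstein--Markov measure $\mu$, and $q_n$ is restricted as in the corresponding error. By Theorem~\ref{thm:rate}, best approximants are optimal, and so are those whose error is within a factor $e^{o(n)}$ of the infimum. We put $dd^c:=\frac i\pi\partial\db$, so that $dd^c\log|q|$ is the current of integration $[q=0]$.

\begin{thm}
\label{thm:poles}
Let $D$ be connected and let $f$ be an admissible Gaussian function. Almost surely, the following holds for every $n$-th root optimal sequence $r_n=p_n/q_n$, normalized by $\|q_n\|_K=1$:
\begin{equation}
\label{eq:poles}
\frac1n\log|q_n|\to(V-L)^+\quad\text{in}\quad L^1_{loc}(\C^d).
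\end{equation}
In particular, $\frac1n[q_n=0]$ converges weakly to $dd^c\max(V,L)$. Furthermore,
\begin{equation}
\label{eq:error}
\frac1n\log|f-r_n|\to2^{1/d}\,(V-L)\quad\text{in}\quad L^1_{loc}(\{0<V<L\}).
\end{equation}
\end{thm}

Since $r_n$ may be taken in lowest terms, this describes the polar divisors themselves. The limit current has no mass in $D$, and its $d$-th power is the equilibrium measure of $\overline D$. When $d=1$ it is the Green equilibrium distribution on $\partial D$ relative to the complement of $K$, and \eqref{eq:poles}, \eqref{eq:error} take the form found in \cite{BSY1,BSY2}, with $\partial D$ in the role of the extremal cut.

\section{The Linearized Problem}
\label{sec:lin}

The next theorem is the core of the paper. It says that, on $K$, the space $\poly_n+f\poly_n$ approximates as well as $\poly_{\theta n}$ does, and that its elements can be no smaller than those of $\poly_{\theta n}$.

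\begin{thm}
\label{thm:lin}
Let $f$ be an admissible Gaussian function. Almost surely, for every $\epsilon>0$ and all large $n$:
\begin{itemize}
\item[(a)] $\rho_{n,\infty}(f)\leq R^{-(\theta-\epsilon)n}$;
\item[(b)] there is a linear map $h\mapsto(p,q)\in\poly_n\times\poly_n$, defined on the bounded holomorphic functions in $D$, such that
\[
\|(p,q)\|_D\leq R^{\epsilon n}\|h\|_D\quad\text{and}\quad\|h-(qf-p)\|_K\leq R^{-(\theta-\epsilon)n}\|h\|_D;
\]
\item[(c)] $\|qf-p\|_K\geq R^{-(\theta+\epsilon)n}\|(p,q)\|_D$ for all $p,q\in\poly_n$.
\end{itemize}
\end{thm}

It is deduced from a model problem whose size stays fixed as $n\to\infty$. For integers $1\leq\nu<k$ put
\[
S:=\{\beta\in\Z_+^d:~1\leq|\beta|\leq\nu\},\qquad T:=\{\alpha\in\Z_+^d:~\nu<|\alpha|\leq k\}.
\]
The \emph{Pad\'e matrix} of $F=\sum F_\gamma w^\gamma\in\poly_k$ is $M(F):=(F_{\alpha-\beta})_{\alpha\in T,\beta\in S}$, where $F_\gamma:=0$ for $\gamma\notin\Z_+^d$. It is called the reduced Pad\'e matrix in \cite{CNOS}.

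\begin{prop}
\label{prop:pade}
Let $1<\tau<\theta$ and $m\geq1$. If $\nu$ is large and $k=\lfloor\tau\nu\rfloor$, then $\poly_k$ has an $m$-dimensional subspace such that $M(F):\C^S\to\C^T$ is onto for each of its nonzero elements $F$.
\end{prop}

\begin{prop}
\label{prop:pencil}
Let $M(\xi)$ be a matrix that depends linearly on $\xi\in\C^m$ and is onto for all $\xi\neq0$. There is a constant $C$, depending only on this family, with the following property. Let $N\geq1$ and $\Lambda\geq2$, and let $A$ be a matrix of the same size as $M(\xi)\otimes I_N$ with $\|A\|\leq\Lambda$. If $\xi$ is a standard Gaussian, then with probability at least $1-C\Lambda^{-2}$ the matrix $A+M(\xi)\otimes I_N$ has a right inverse of norm at most $\Lambda^{CN^{2/m}}$.
\end{prop}

What matters here is the exponent $N^{2/m}$. When $m=1$, a Jordan block shows that the norm can be of order $\Lambda^{N-1}$. We shall have $N\asymp n^d$ and need a bound $e^{o(n)}$, which is why $m$ must be large.

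\section{Proofs}
\label{sec:proofs}

\subsection{Proof of Proposition~\ref{prop:pade}}

The $i$-th \emph{layer} is the set of $\beta\in\Z_+^d$ of degree $|\beta|=i$. It has $\ell_i=\binom{i+d-1}{d-1}$ elements. A \emph{slab} is a union of consecutive layers. We write $\leq$ for the coordinatewise order and $\prec$ for the graded lexicographic order on $\Z^d$. The latter is total and translation invariant, and it refines the degree. Monomials in the variables $F_\gamma$ are ordered lexicographically, with $F_\gamma$ the larger variable when $\gamma$ is larger for $\prec$.

A \emph{matching} of $A\subset T$ is an injection $\sigma:A\to S$ with $\sigma(\alpha)\leq\alpha$. It is \emph{stable} if there are no $\alpha,\alpha'\in A$ with
\[
\alpha'\prec\alpha,\qquad\sigma(\alpha')\prec\sigma(\alpha),\qquad\sigma(\alpha')\leq\alpha.
\]
The use of a distinguished matching to show that a determinant is nonzero goes back to the acyclic matchings of \cite{FL,AFKL}.

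\begin{lem}
\label{lem:lead}
If $\sigma$ is a stable matching of $T$, then the minor of $M(F)$ with columns $\sigma(T)$ has leading monomial $\prod_{\alpha\in T}F_{\alpha-\sigma(\alpha)}$.
\end{lem}
\begin{proof}
The terms of the minor correspond to the matchings of $T$ onto $\sigma(T)$. Let $\sigma'\neq\sigma$ be one of them. Regard both as sets of pairs $(\alpha,\beta)$, label each pair by $\alpha-\beta$, and let $\gamma$ be the largest label in the symmetric difference. Suppose that $(\alpha,\beta)\in\sigma'\setminus\sigma$ has label $\gamma$, and write $\beta=\sigma(\alpha')$. The pairs $(\alpha,\sigma(\alpha))$ and $(\alpha',\beta)$ lie in $\sigma\setminus\sigma'$. Their labels differ from $\gamma$ and so are smaller. Thus $\beta\prec\sigma(\alpha)$ and $\alpha'\prec\alpha$, while $\beta\leq\alpha$. This contradicts stability. Hence all pairs with label $\gamma$ in the symmetric difference belong to $\sigma$, and the monomial of $\sigma$ is strictly larger than that of $\sigma'$.
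\end{proof}

Stable matchings are found greedily. We analyze the procedure with an exponential potential, as is done in on-line load balancing \cite{AAFPW}.

\begin{lem}
\label{lem:slab}
For each $\epsilon>0$ there is $C_0$ with the following property. If $2\leq\nu<k\leq2\nu$ and the slabs $A\subset T$, $B\subset S$ satisfy
\begin{equation}
\label{eq:slab}
|B|\geq(1+\epsilon)|A|+C_0\nu^{d-1}\log\nu,
\end{equation}
then $A$ has a stable matching into $B$.
\end{lem}
\begin{proof}
Let $B$ consist of the layers $i_0,\ldots,i_1$. Go through $A$ in decreasing order, and give each $\alpha$ the $\prec$-smallest unused $\beta\leq\alpha$ with $|\beta|\geq i_0$. Halt if some $\beta$ of degree $i_1+1$ is given out. Until that happens a choice is always available, since $|\alpha|\geq i_1+1$. If the process does not halt, it produces a stable matching into $B$.

Choose $\eta>0$ so small that $0<e^\eta/(1-\eta e^\eta)\leq1+\epsilon$. Put $\lambda:=\eta/\ell_k$ and $w_i:=\exp\{\lambda\sum_{i_0\leq j<i}\ell_j\}$. Consider the random chain $0=b_0\leq b_1\leq\cdots$ in which $b_{i+1}$ is obtained by adding $1$ to the $l$-th coordinate of $b_i$ with probability $(b_{i,l}+1)/(i+d)$. By induction, $b_i$ is uniformly distributed on the $i$-th layer. If $U$ is the set of indices used so far, let
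\[
X_U:=1+\sum_{i:\,b_i\in U}(w_{i+1}-w_i),\qquad\Phi(U):=\E X_U.
\]
When $\alpha$ receives an index of degree $i$, $\Phi$ increases by $(w_{i+1}-w_i)/\ell_i$, which lies between $\lambda w_i$ and $\lambda e^\eta w_i$. At that moment all $\beta\leq\alpha$ with $i_0\leq|\beta|<i$ have been used. So from then on $X_U\geq w_i$ on the event $b_{|\alpha|}=\alpha$.

Let $U$ and $U'$ be the used sets before and after the $j$-th layer of $A$ is treated, wholly or in part. Then
\[
\Phi(U')-\Phi(U)\leq\lambda e^\eta\sum_{|\alpha|=j}\E\left[X_{U'}\,|\,b_j=\alpha\right]=\lambda e^\eta\ell_j\Phi(U').
\]
Since $1/(1-x)\leq e^{x/(1-x)}$ for $0\leq x<1$, we get $\Phi(U')\leq\Phi(U)e^{(1+\epsilon)\lambda\ell_j}$. Thus $\Phi\leq e^{(1+\epsilon)\lambda|A|}$ at all times. If the process halts, then $\Phi\geq\lambda w_{i_1+1}=\lambda e^{\lambda|B|}$, and so $|B|\leq(1+\epsilon)|A|+\lambda^{-1}\log(1/\lambda)$. This contradicts \eqref{eq:slab} when $C_0$ is large.
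\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:pade}]
As $\tau^d<2$, we can fix $\epsilon>0$ with $\epsilon^d+(1+\epsilon)(\tau^d-1)<1$. We claim that for large $\nu$, and every set $\Gamma$ of fewer than $m$ indices, $T$ has a stable matching with no label in $\Gamma$.

Cut $T$, from the top down, into $O(\sqrt\nu)$ slabs $A_1,A_2,\ldots$ of at most $\sqrt\nu$ layers each. Let $j_s$ be the top degree in $A_s$. We choose slabs $B_1,B_2,\ldots$ from the bottom up. At step $s$, let $i$ be the first degree above $B_{s-1}$, with $i=\lceil\epsilon\nu\rceil$ when $s=1$. Every layer above $\epsilon\nu$ has at least $c\nu^{d-1}$ elements. Hence the shortest slab $B$ that starts at $i$ and satisfies \eqref{eq:slab} with $A=A_s$ has $O(\sqrt\nu)$ layers. It follows that, with an integer $h=O(\sqrt\nu)$ independent of $s$ and $i$,
\[
|\alpha|-|\beta|\in(j_s-i-h,\,j_s-i],\qquad\alpha\in A_s,\ \beta\in B.
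\]
If this interval contains the degree of some $\gamma\in\Gamma$, replace $i$ by $i+h$ and try again. Otherwise put $B_s:=B$. After a jump caused by $\gamma$, the quantity $j_s-i$ stays below $|\gamma|$ for good. So there are fewer than $m$ jumps in all.

All the degrees reached are $O(\nu)$. The number of indices up to the top of the last slab is therefore at most
\[
N_{\lceil\epsilon\nu\rceil}+(1+\epsilon)|T|+O\big(\nu^{d-1/2}\log\nu\big),
\]
uniformly in $\Gamma$. This is less than $N_\nu$ for large $\nu$, so all $B_s$ lie in $S$. Match $A_s$ into $B_s$ by Lemma~\ref{lem:slab}. If $\alpha'\prec\alpha$ lie in different slabs, then $\sigma(\alpha')\succ\sigma(\alpha)$. Hence the union of these matchings is stable, which proves the claim.

Let $\mathcal I$ be the ideal of the $|T|\times|T|$ minors of $M(F)$. By the claim and Lemma~\ref{lem:lead}, given fewer than $m$ variables, the initial ideal of $\mathcal I$ contains a monomial free of them. Its zero set is a union of coordinate subspaces, and so has codimension at least $m$. A homogeneous ideal and its initial ideal have the same Hilbert function. Thus the cone $\{F:M(F)\text{ is not onto}\}$ has codimension at least $m$, and a generic $m$-dimensional subspace meets it only at $0$.
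\end{proof}

\subsection{Proof of Proposition~\ref{prop:pencil}}

Let $B(\xi):=M(\xi)^\top$. Its maximal minors are homogeneous and vanish simultaneously only at $0$. By the Nullstellensatz, the ideal they generate contains all monomials of some degree $j\geq1$. Cramer's rule then gives matrices $G_\alpha(\xi)$, with entries homogeneous of degree $j-1$, such that
\[
G_\alpha(\xi)B(\xi)=\xi^\alpha I,\qquad\alpha\in\Z_+^m,\ |\alpha|=j.
\]
For $\delta>0$, let $Z$ be the set of those $\xi$ with $|\xi|\leq\Lambda$ for which some unit vector $v$ satisfies $\|(A^\top+B(\xi)\otimes I_N)v\|\leq\delta$. If $|\xi|\leq\Lambda$ and $\xi\notin Z$, there is a right inverse of norm at most $1/\delta$. For $\xi\in Z$ and a corresponding $v$ we have
\begin{equation}
\label{eq:reduce}
\big\|\xi^\alpha v+(G_\alpha(\xi)\otimes I_N)A^\top v\big\|\leq C\Lambda^j\delta,\qquad|\alpha|=j.
\end{equation}
Put $x:=(\xi^\beta v)_{|\beta|<j}$. This vector has dimension $N'\leq CN$, and $\|x\|\geq1$. The second term in \eqref{eq:reduce} is the image of $x$ under a matrix that depends on neither $\xi$ nor $v$. Hence there are $N'\times N'$ matrices $X_1,\ldots,X_m$, determined by $A$, such that
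\begin{equation}
\label{eq:eigen}
\|X_i\|\leq C\Lambda\quad\text{and}\quad\|X_ix-\xi_ix\|\leq C\Lambda^j\delta.
\end{equation}

Let $h:=\lceil(N')^{2/m}\rceil$. There are more than $(N')^2$ ordered products $X^\alpha:=X_1^{\alpha_1}\cdots X_m^{\alpha_m}$ with all $\alpha_i\leq h$. So they satisfy a relation $\sum a_\alpha X^\alpha=0$ with $\max|a_\alpha|=1$. Applying \eqref{eq:eigen} to one factor at a time, from the right, gives $\|X^\alpha x-\xi^\alpha x\|\leq\Lambda^{Ch}\delta$. The matrices need not commute for this. Consequently the polynomial $P(\xi):=\sum a_\alpha\xi^\alpha$, of degree at most $mh$, satisfies $|P|\leq\Lambda^{C_1h}\delta$ on $Z$.

On the other hand, the maximum of $|P|$ on the unit polydisk is at least $1$. Take $\delta:=\Lambda^{-(C_1+m(2m+2))h}$. If $|Z|>0$, the Remez inequality \eqref{eq:remez} in the ball of radius $\sqrt m\,\Lambda$ gives
\[
1\leq\left(C\Lambda^{2m}/|Z|\right)^{mh}\Lambda^{-(2m+2)mh}.
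\]
Thus $|Z|\leq C\Lambda^{-2}$. The Gaussian density is bounded, and $|\xi|>\Lambda$ has probability at most $m\Lambda^{-2}$, so the proposition follows. \qed

\subsection{Proof of Theorem~\ref{thm:lin}}

Randomness enters through the following standard splitting.

\begin{lem}
\label{lem:split}
Let $h_1,\ldots,h_M\in H$ and $\sum\|h_l\|_H^2\leq1$. On an enlarged probability space, $f=g+\sum\xi_lh_l$, where $\xi$ is a standard Gaussian independent of $g$, and $\E|g|^2\leq\E|f|^2$ in $D$.
\end{lem}
\begin{proof}
The variables $\sum_jc_j\langle e_j,h_l\rangle$ have a covariance matrix $\Sigma$ of trace at most $1$. Obtain $\xi$ by adding to them an independent complex Gaussian vector with covariance $I-\Sigma$. Then $\E[f\bar\xi_l]=h_l$. So $g:=f-\sum\xi_lh_l$ is uncorrelated with $\xi$, and hence independent of it.
\end{proof}

In the next two lemmas $a$ is a large integer.

\begin{lem}
\label{lem:Q}
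There are $Q=(Q_1,\ldots,Q_d)\in(\poly_a)^d$ and numbers $L-2/a\leq s_a<t_a\leq L-1/a$ with $t_a-s_a\geq a^{-C}$ such that
\[
|Q|\leq a^Ce^{a(V-L)}\ \text{ on }\C^d\qquad\text{and}\qquad|Q|\geq1\ \text{ on }\{s_a\leq V\leq t_a\}.
\]
\end{lem}
\begin{proof}
We first show that for each $z_0\in D$ there is $P\in\poly_a$ with
\begin{equation}
\label{eq:peak}
P(z_0)=1\quad\text{and}\quad\|P\|_K\leq a^Ce^{-aV(z_0)}.
\end{equation}
By \eqref{eq:holder}, $aV$ has bounded oscillation on balls of radius $r:=a^{-1/\kappa}$. Let $\chi$ be a cutoff function supported in $|z-z_0|<r$, equal to $1$ for $|z-z_0|<r/2$, with $|\nabla\chi|\leq C/r$. Solve $\db u=\db\chi$ by Theorem~H with the weight $2(a-1)(V-V(z_0))+2d\log|z-z_0|$. Then $P:=\chi-u$ is entire, and the singularity of the weight forces $u(z_0)=0$. Moreover,
\[
\int|P|^2e^{-2(a-1)(V-V(z_0))}(1+|z|^2)^{-d-2}\leq a^C.
\]
So $P\in\poly_a$, and the mean value inequality on balls of radius $r$ centered on $K$ gives \eqref{eq:peak}.

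Let $P_1,\ldots,P_{N_a}$ be the Lagrange polynomials for Fekete points of degree $a$ on $K$, so that $\|P_i\|_K\leq1$. Expanding $P$ in them shows that $\sum|P_i|^2\geq a^{-C}e^{2aV}$ in $D$. Define $G=(G_1,\ldots,G_d)$ by $G_j:=R^{-a}\sum_i\xi_{ji}P_i$, with independent standard Gaussians $\xi_{ji}$. With probability tending to $1$, all $|\xi_{ji}|\leq a$. In that case $|G|\leq a^Ce^{a(V-L)}$, and Cauchy's estimates give $|\nabla G|\leq a^{C_1}$ in $D$. Also, if $L-2/a\leq V(z)<L$, then for every $x>0$ the probability that $|G(z)|\leq x$ is at most $(a^{C_2}x)^{2d}$.

Divide $[L-2/a,L-1/a)$ into $J:=\lceil a^{2d(C_1+C_2)+1}\rceil$ equal half-open intervals. One of them, $I$, has $|V^{-1}(I)|\leq|D|/J$. Let $[s_a,t_a]$ be its middle third. By \eqref{eq:holder}, there is $\varrho=a^{-C}$ such that the balls of radius $\varrho$ centered on $\Sigma:=\{s_a\leq V\leq t_a\}$ lie in $V^{-1}(I)$. If the gradient bound holds and $|G|\leq\varrho$ somewhere on $\Sigma$, then the set
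\[
\{z\in V^{-1}(I):~|G(z)|\leq2a^{C_1}\varrho\}
\]
contains a ball of radius $\varrho$. But the expected volume of this set is at most $C\varrho^{2d}/a$. So with probability tending to $1$ we have $|G|>\varrho$ on $\Sigma$, and $Q:=G/\varrho$ has both properties.
\end{proof}

Fix one such $Q$ for each $a$, and put $\Omega:=D_{t_a}$. This open set is pseudoconvex. We give $\mathcal B:=\poly_{(d+1)a}$ the norm of $A^2(\Omega)$. By \eqref{eq:nikol}, $\|b\|_D\leq a^C\|b\|_{2,\Omega}$ for $b\in\mathcal B$.

\begin{lem}
\label{lem:div}
For fixed $k$ there are linear maps $\Pi_\alpha:A^2(\Omega)\to\mathcal B$, $|\alpha|\leq k$, of norm at most $a^C$, such that
\[
\Big\|h-\sum_{|\alpha|\leq k}Q^\alpha\,\Pi_\alpha h\Big\|_K\leq a^CR^{-(k+1)a}\|h\|_{2,\Omega}.
\]
\end{lem}
\begin{proof}
By \eqref{eq:dist}, there is a cutoff function $\chi$, compactly supported in $\Omega$ and equal to $1$ near $K_{s_a}$, with $|\nabla\chi|\leq a^C$. Note that $|Q|\leq a^C$ in $\Omega$, and that $|Q|\geq1$ at the points of $\Omega$ where $\chi\neq1$. Let $\|h\|_{2,\Omega}=1$. Theorem~H gives $u$ on $\C^d$ with
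\[
\db u=h\,\db\chi\quad\text{and}\quad\int|u|^2|Q|^{-2d-2}(1+|z|^2)^{-2}\leq a^C.
\]
The function $b:=\chi h-u$ is entire. By this estimate, $b\in\mathcal B$ and $\|b\|_{2,\Omega}\leq a^C$. Since $h-b=(1-\chi)h+u$, we also have $\int_\Omega|h-b|^2|Q|^{-2d-2}\leq a^C$. Theorem~Sk now yields
\[
h=b+\sum_{j=1}^dQ_jh_j,\qquad\|h_j\|_{2,\Omega}\leq a^C.
\]
Taking the decomposition of least Hilbert norm makes $b$ and $h_j$ linear in $h$. Apply it to each $h_j$, and so on, $k+1$ times in all. This defines the $\Pi_\alpha$ and leaves a remainder $\sum_{|\alpha|=k+1}Q^\alpha h_\alpha$ with $\|h_\alpha\|_{2,\Omega}\leq a^C$. Finally, $|Q|\leq a^CR^{-a}$ on $K$, and $K$ stays at a fixed distance from $\partial\Omega$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}, parts (a) and (b)]
It is enough to treat one $\epsilon$. Put $m:=4d$. Choose $\tau\in(1,\theta)$ and $\nu$ so that Proposition~\ref{prop:pade} applies and
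\begin{equation}
\label{eq:nu}
\tau\nu/(\nu+d+1)>\theta-\epsilon.
\end{equation}
Let $F^{(1)},\ldots,F^{(m)}\in\poly_k$ span the subspace given by that proposition. These data stay fixed while $a\to\infty$.

We have $\|Q\|_D\leq a^C$. By Definition~\ref{df:gauss}(ii), Lemma~\ref{lem:split} applies to $h_i:=\lambda F^{(i)}\circ Q$ with a suitable $\lambda=a^{-C}$. Thus
\[
f=g+\lambda F\circ Q,\qquad F:=\textstyle\sum_i\xi_iF^{(i)}.
\]
By Definition~\ref{df:gauss}(i), the expected integrals of $|f|^2$ and $|g|^2$ over $D_{L-1/(2a)}$ are at most $a^C$. By \eqref{eq:dist} and the mean value inequality, we therefore have $\|f\|_\Omega+\|g\|_\Omega+|\xi|\leq a^C$ with probability $1-O(a^{-2})$.

For $\mathbf b=(b_\beta)\in\mathcal B^S$ put $q_{\mathbf b}:=\sum_{\beta\in S}Q^\beta b_\beta$, and define $A:\mathcal B^S\to\mathcal B^T$ by
\[
A\mathbf b:=\big(\lambda^{-1}\Pi_\alpha(gq_{\mathbf b})\big)_{\alpha\in T}.
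\]
This map is independent of $\xi$, and $\|A\|\leq a^C$ when $\|g\|_\Omega\leq a^C$. Condition on $g$ and apply Proposition~\ref{prop:pencil} with $\Lambda=a^C$ and $N=\dim\mathcal B=O(a^d)$. With probability $1-O(a^{-2})$, the map $A+M(F)\otimes I_N$ has a right inverse of norm at most $a^{C\sqrt a}$.

Suppose that all these events occur, and let $h\in A^2(\Omega)$. Use the right inverse to solve
\begin{equation}
\label{eq:system}
\Pi_\alpha(gq_{\mathbf b})+\lambda\sum_{\beta\in S}F_{\alpha-\beta}b_\beta=\Pi_\alpha h,\qquad\alpha\in T,
\end{equation}
and put $q:=q_{\mathbf b}$. Lemma~\ref{lem:div}, applied to $h-gq$, gives
\[
h-qf=\sum_{|\alpha|\leq k}Q^\alpha\,\Pi_\alpha(h-gq)-\lambda\sum_{|\alpha|\leq k+\nu}Q^\alpha\sum_{\beta\in S}F_{\alpha-\beta}b_\beta+\text{remainder}.
\]
The terms with $\alpha\in T$ cancel by \eqref{eq:system}. Denote the sum of the terms with $|\alpha|\leq\nu$ by $-p$. What is left are the remainder and terms with $|\alpha|>k$. Hence $p,q\in\poly_{(\nu+d+1)a}$ depend linearly on $h$, and with $\Delta:=a^{C\sqrt a}\|h\|_{2,\Omega}$ we have
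\begin{equation}
\label{eq:main}
\|(p,q)\|_D\leq\Delta,\qquad\|q\|_K\leq R^{-a}\Delta,\qquad\|h-(qf-p)\|_K\leq R^{-\tau\nu a}\Delta.
\end{equation}
The middle estimate holds because $0\notin S$.

The existence of a linear map satisfying \eqref{eq:main}, together with the bound $\|f\|_\Omega\leq a^C$, is a property of $f$ alone. By the Borel--Cantelli lemma, it holds almost surely for all large $a$. Given $n$, take $a:=\lfloor n/(\nu+d+1)\rfloor$. Then (b) follows from \eqref{eq:nu} and \eqref{eq:main}. For (a), take $h=f$. Then $\|q\|_K\to0$, so $r:=p/(q-1)$ has no poles on $K$, and
\[
f-r=\big(f-(qf-p)\big)/(1-q)
\]
obeys the required bound.
\end{proof}

Part (c) follows from (b) with no further use of probability.

\begin{lem}
\label{lem:prod}
For each $\eta>0$ there is $\delta>0$ such that $\|Pu\|_D\geq e^{-3\eta n}\|P\|_D\|u\|_D$ for all $n$, $P\in\poly_n$ and $u\in\poly_{\lfloor\delta n\rfloor}$.
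\end{lem}
\begin{proof}
We may assume that $\eta<L$ and $\|P\|_D=1$. By \eqref{eq:bw}, $|P(z_0)|\geq e^{-\eta n}$ at some $z_0\in K_{L-\eta}$. Let $B\subset D$ be a ball centered at $z_0$ whose radius depends only on $\eta$. The function $\log|P|$ is nonpositive on $B$, and its mean there is at least $-\eta n$. So $|P|\geq e^{-2\eta n}$ on a set $E\subset B$ with $|E|\geq|B|/2$. By \eqref{eq:remez}, $\|u\|_D\leq C^{\delta n}\|u\|_E$, where $C$ depends on $\eta$ but not on $\delta$. Choose $\delta$ with $C^\delta\leq e^\eta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:lin}, part (c)]
Suppose that for infinitely many $n$ some pair $(p_0,q_0)$ violates (c). Put $n':=n+\lfloor\delta n\rfloor$ and
\[
Y:=\{(up_0,uq_0):~u\in\poly_{\lfloor\delta n\rfloor}\}\subset\poly_{n'}\times\poly_{n'}.
\]
By Lemma~\ref{lem:prod}, we can fix $\delta\in(0,\epsilon/(2\theta))$ so that all $(p,q)\in Y$ satisfy
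\begin{equation}
\label{eq:Y}
\|qf-p\|_K\leq R^{-(\theta+\epsilon/2)n}\|(p,q)\|_D\leq R^{-\theta n'}\|(p,q)\|_D.
\end{equation}
Now let $\epsilon'>0$ be small and $j:=\lfloor(\theta-2\epsilon')n'\rfloor$. Apply (b), with $\epsilon'$ and $n'$, to a nonzero $h\in\poly_j$. Since $\|h\|_K\geq R^{-j}\|h\|_D$, for large $n$ the resulting pair satisfies
\[
\|qf-p\|_K\geq\tfrac12R^{-j}\|h\|_D>R^{-\theta n'}\|(p,q)\|_D.
\]
So the map in (b) is injective on $\poly_j$, and by \eqref{eq:Y} its image meets $Y$ only at $0$. Hence $N_j+N_{\lfloor\delta n\rfloor}\leq2N_{n'}$. In the limit,
\[
(\theta-2\epsilon')^d(1+\delta)^d+\delta^d\leq2(1+\delta)^d.
\]
As $\theta^d=2$, this is false for small $\epsilon'$.
\end{proof}

\subsection{Proofs of Theorem~\ref{thm:rate} and Theorem~\ref{thm:poles}}

\begin{proof}[Proof of Theorem~\ref{thm:rate}]
Since $\rho_{n,2}\leq\rho_{n,\infty}$, the upper bounds follow from Theorem~\ref{thm:lin}(a). For the lower bounds, we claim that in either of the two norms
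\begin{equation}
\label{eq:transfer}
\|qf-p\|_K\leq e^{o(n)}\|q\|_K\left(\|f-p/q\|+R^{-3n}\right),
\end{equation}
uniformly in $p,q\in\poly_n$. For the uniform norm this is clear. For $L^2(\mu)$, Theorem~BWS gives $f_n\in\poly_{4n}$ with $\|f-f_n\|_K\leq R^{-3n}$ when $n$ is large, and we apply the Bernstein--Markov inequality to $qf_n-p$. As $\theta<3$ and $\|q\|_K\leq\|(p,q)\|_D$, the lower bounds follow from \eqref{eq:transfer} and Theorem~\ref{thm:lin}(c).
\end{proof}

The idea behind Theorem~\ref{thm:poles} is that an optimal approximant has no parameters to spare. If \eqref{eq:poles} failed, it would use fewer than $2N_n$ of them. If \eqref{eq:error} failed, it would predict more than $2N_n$ independent values of $f$. The next lemma, which resembles the sample compression arguments of learning theory, makes this precise.

\begin{lem}
\label{lem:compress}
Let $x_1,\ldots,x_M\in D$, and let $h_l\in H$ satisfy $\sum\|h_l\|_H^2\leq1$, $h_l(x_l)=\epsilon_l>0$, and $h_l(x_i)=0$ for $i\neq l$. Let $W$ be a linear space of pairs of polynomials of dimension $w$, let $J\geq1$ be an integer, and let $s>0$. The probability that some $(p,q)\in W$ satisfies
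\begin{equation}
\label{eq:event}
|(qf-p)(x_l)|\leq s\epsilon_l\ \text{ for all }l,\qquad|q(x_l)|\geq1\ \text{ for at least }w+J\text{ indices }l,
\end{equation}
is at most $2^M\big((w+1)s\big)^{2J}$.
\end{lem}
\begin{proof}
Use Lemma~\ref{lem:split} and condition on $g$. The numbers $y_l:=f(x_l)/\epsilon_l$ become independent translates of standard Gaussians. For $y\in\C^M$, consider the linear forms $\phi_l^y(p,q):=y_lq(x_l)-p(x_l)/\epsilon_l$ on $W$. There is a set $I$ of at most $w$ indices such that
\begin{equation}
\label{eq:basis}
\phi_l^y=\sum_{i\in I}c_{li}\phi_i^y\quad\text{with}\quad|c_{li}|\leq1,\qquad1\leq l\leq M.
\end{equation}
Indeed, pick among these forms a basis of their span whose determinant has the largest modulus, and use Cramer's rule.

Let $Y_I$ be the set of $y$ for which \eqref{eq:basis} holds and \eqref{eq:event} has a solution. Fix the coordinates in $I$. If the corresponding section of $Y_I$ is not empty, choose one point $y$ in it and one solution $(p,q)$ for that point. For any $y'$ in the section, $\phi_i^{y'}=\phi_i^y$ when $i\in I$. So \eqref{eq:basis} for $y'$ gives $|\phi_l^{y'}(p,q)|\leq ws$ for all $l$, and therefore
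\[
|y_l'-y_l|\,|q(x_l)|\leq(w+1)s.
\]
Thus $J$ of the coordinates outside $I$ are confined to fixed disks of radius $(w+1)s$. Hence $Y_I$ has probability at most $((w+1)s)^{2J}$, and it remains to sum over $I$.
\end{proof}

Let $\omega$ be a continuous function on $D$. We write $u_n\lesssim\omega$ if $\limsup\sup_E(u_n-\omega)\leq0$ for every compact $E\subset D$. A \emph{scheme for $\omega$} is a sequence of finite sets $X_n$, all in one compact subset of $D$, with the following property for some $\eta>0$. For each $x\in X_n$ there is a polynomial $P_x$ of degree $O(n)$, equal to $1$ at $x$ and to $0$ on the rest of $X_n$, such that
\[
\|P_x\|_D\leq e^{-n(\omega(x)+\eta)}.
\]
The \emph{density} of the scheme is $\liminf|X_n|/N_n$.

\begin{lem}
\label{lem:scheme}
Let $W_n\subset\poly_n\times\poly_n$ be linear spaces, and let $\omega$ have a scheme of density greater than $\limsup\dim W_n/N_n$. Almost surely, there is no infinite sequence of indices $n$ and pairs $(p_n,q_n)\in W_n$ such that
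\[
\tfrac1n\log|q_n|\to0\ \text{ in measure on }D\qquad\text{and}\qquad\tfrac1n\log|q_nf-p_n|\lesssim\omega.
\]
\end{lem}
\begin{proof}
As $q_n$ might be small on all of $X_n$, we translate the nodes. By \eqref{eq:holder} and \eqref{eq:bw}, there is a ball $B$ about $0$ such that the sets $X_n+B$ lie in one compact subset of $D$ and
\[
|\omega(x+\zeta)-\omega(x)|\leq\eta/5,\qquad\|P_x(\cdot-\zeta)\|_D\leq e^{\eta n/5}\|P_x\|_D
\]
for $x\in X_n$ and $\zeta\in B$. Put $\epsilon_x:=e^{n(\omega(x)+3\eta/4)}$ and $h_x:=\epsilon_xP_x(\cdot-\zeta)$, so that $\|h_x\|_D\leq e^{-\eta n/20}$. The $P_x$ are linearly independent, so $M:=|X_n|=O(N_n)$. For large $n$, Lemma~\ref{lem:compress} therefore applies to the nodes $X_n+\zeta$, with
\[
W=W_n,\qquad s=e^{-\eta n/4},\qquad J=\lfloor(M-\dim W_n)/2\rfloor\geq cM.
\]
It shows that for each $\zeta$ the event \eqref{eq:event} has probability at most $e^{-n}$. By Fubini's theorem, the volume of the set of $\zeta\in B$ for which this event occurs tends to $0$ almost surely.

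Suppose that a sequence as in the statement exists. For large $n$, the pair $e^{\eta n/4}(p_n,q_n)$ satisfies the first condition in \eqref{eq:event} for all $\zeta\in B$. The number of $x\in X_n$ with $|q_n(x+\zeta)|<e^{-\eta n/4}$ has mean $o(M)$ over $\zeta\in B$, by convergence in measure. So the second condition holds for most $\zeta\in B$, which is a contradiction.
\end{proof}

\begin{lem}
\label{lem:dense}
Let $0<t<L$, and let $u_E$ denote the relative extremal function of $E$ in $D$ \textnormal{(}Section~\ref{ss:cap}\textnormal{)}.
\begin{itemize}
\item[(i)] The function $\theta\max(V-L,t-L)$ has schemes of density arbitrarily close to $2$.
\item[(ii)] If $B\subset D\setminus K_t$ is a closed ball and $E=K_t\cup B$, then $\theta(L-t)u_E$ has a scheme of density greater than $2$.
\end{itemize}
\end{lem}
\begin{proof}
Let $1<\tau<\theta$. For (i), take Fekete points of degree $\lfloor\tau n\rfloor$ on $K_t$. By \eqref{eq:bw}, their Lagrange polynomials are bounded by $e^{\tau n(L-t)}$ in $D$. So they form a scheme of density $\tau^d$.

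For (ii), put $v:=\tau(L-t)u_E$. For a large integer $A$ we have $v\geq A(V-L)$ in $D$. Extend $v$ by $A(V-L)$ outside $D$. By gluing, $v/A$ is a continuous function in $\lel$. By \eqref{eq:level}, it is the largest function in $\lel$ that does not exceed $v/A$ on $\overline D$. Take Fekete points of degree $An$ on $\overline D$ with weight $v/A$, and let $X_n$ consist of those in the open set $\{u_E<-1/2\}$. By \eqref{eq:lagrange}, their Lagrange polynomials satisfy $\|P_x\|_D\leq e^{-nv(x)}$. So $X_n$ is a scheme for $\theta(L-t)u_E$, with $\eta=(\theta-\tau)(L-t)/2$. By Theorem~BBW, its density is at least
\[
\int_E(dd^cv)^d=\tau^d(L-t)^d\,\cp(E,D).
\]
By \eqref{eq:strict}, this exceeds $2$ when $\tau$ is close to $\theta$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:poles}]
We shall apply Lemma~\ref{lem:scheme} only to pairs $(\{W_n\},\omega)$ that are determined by rational parameters. There are countably many of these. So we may assume that $f$ satisfies Theorem~\ref{thm:lin}, and also the conclusion of Lemma~\ref{lem:scheme} for each such pair that meets the hypothesis of that lemma.

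\emph{Step 1: the behavior in $D$.} Let $p_n/q_n$ be optimal with $\|q_n\|_K=1$, and put $\Delta_n:=q_nf-p_n$. By \eqref{eq:transfer} and Theorem~\ref{thm:lin}(c),
\[
\|\Delta_n\|_K\leq R^{-\theta n}e^{o(n)}\quad\text{and}\quad\|(p_n,q_n)\|_D\leq e^{o(n)}.
\]
For each $t<L$ we thus have $\|\Delta_n\|_{D_t}\leq e^{o(n)}$, and \eqref{eq:two} gives $\frac1n\log|\Delta_n|\leq\theta L(V/t-1)+o(1)$ in $D_t$. Letting $t\to L$, we obtain
\begin{equation}
\label{eq:upper}
\tfrac1n\log|\Delta_n|\lesssim\theta(V-L).
\end{equation}
By \eqref{eq:bw}, $\frac1n\log|q_n|\leq(V-L)^++o(1)$, and the maximum of this function on $K$ is $0$. So the sequence is relatively compact in $L^1_{loc}(\C^d)$. Any plurisubharmonic limit point $\varphi$ satisfies $\varphi\leq(V-L)^+$, and $\max_K\varphi\geq0$ by Hartogs' lemma. As $D$ is connected, the maximum principle gives $\varphi\equiv0$ in $D$. In particular, $\frac1n\log|q_n|\to0$ in measure on $D$.

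\emph{Step 2: proof of \eqref{eq:poles}.} Suppose that along a subsequence the limit satisfies $\varphi(z_0)<(V(z_0)-L)^+$ at some point. By the definition of $V$ and \eqref{eq:bw}, there are $l\geq1$ and $G\in\poly_l$ with $\|G\|_D\leq1$ and $\frac1l\log|G(z_0)|>\varphi(z_0)$; if $V(z_0)\leq L$, take $G=1$. Since $\varphi$ is upper semicontinuous, there are a closed ball $B$ with rational center and radius, and rational numbers $b$ and $\eta\in(0,L)$, such that
\[
\varphi<b-4\eta\quad\text{and}\quad\tfrac1l\log|G|>b\quad\text{on }B.
\]
By Hartogs' lemma, $\|q_n\|_B\leq e^{n(b-4\eta)}$ for large $n$ in the subsequence.

Choose a basis of $\poly_n$ that is orthonormal in $L^2(D)$ and orthogonal in $L^2(B)$. Let $W_n'$ be spanned by the basis elements whose norm in $L^2(B)$ is less than $e^{n(b-2\eta)}$. This space depends only on $B$, $b$ and $\eta$. To bound its dimension, consider the polynomials
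\[
P=G^{\lfloor(1-\delta)n/l\rfloor}u,\qquad u\in\poly_{\lfloor\delta n\rfloor}.
\]
For small $\delta$ and large $n$, \eqref{eq:remez} gives $\|P\|_B\geq e^{n(b-\eta)}\|P\|_D$. By \eqref{eq:nikol} for the ball, $\|P\|_{2,B}\geq e^{n(b-2\eta)}\|P\|_{2,D}$. So no such $P\neq0$ lies in $W_n'$, and $\limsup\dim W_n'/N_n\leq1-\delta^d$.

Let $\tilde q_n$ be the orthogonal projection of $q_n$ onto $W_n'$. Then
\[
\|q_n-\tilde q_n\|_{2,D}\leq e^{-n(b-2\eta)}\|q_n\|_{2,B}\leq Ce^{-2\eta n},
\]
and so $\|q_n-\tilde q_n\|_D\leq e^{-\eta n}$ for large $n$. Hence $\frac1n\log|\tilde q_n|\to0$ in measure on $D$, and by \eqref{eq:upper},
\[
\tfrac1n\log|\tilde q_nf-p_n|\lesssim\max\{\theta(V-L),-\eta\}.
\]
By Lemma~\ref{lem:dense}(i) with $t=L-\eta/\theta$, this contradicts Lemma~\ref{lem:scheme} for $W_n=\poly_n\times W_n'$. Thus $\varphi=(V-L)^+$.

\emph{Step 3: proof of \eqref{eq:error}.} By \eqref{eq:upper}, every subsequence of $\frac1n\log|\Delta_n|$ has a further subsequence with a limit $\psi\leq\theta(V-L)$ in $D$. Either $\psi$ is plurisubharmonic and the convergence is in $L^1_{loc}$, or $\psi\equiv-\infty$ and the convergence is locally uniform. Suppose that $\psi(z_0)<\theta(V(z_0)-L)$ at a point with $0<V(z_0)<L$. Choose a rational $t\in(0,V(z_0))$ with $\psi(z_0)<\theta(t-L)$, and then a rational closed ball $B\subset D\setminus K_t$ on which $\psi<\theta(t-L)$.

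Now $\psi\leq0$ in $D$ and $\psi\leq\theta(t-L)$ on $E:=K_t\cup B$. Hence $\psi\leq\theta(L-t)u_E$, and Hartogs' lemma gives $\frac1n\log|\Delta_n|\lesssim\theta(L-t)u_E$ along the subsequence. By Lemma~\ref{lem:dense}(ii), this contradicts Lemma~\ref{lem:scheme} for $W_n=\poly_n\times\poly_n$. So $\psi=\theta(V-L)$ in $\{0<V<L\}$. Since $f-r_n=\Delta_n/q_n$, \eqref{eq:error} now follows from \eqref{eq:poles}.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:counter}}

In one variable, a lacunary series is badly approximable only for a sparse set of degrees. We place different lacunary series on different lines, so that every degree is bad for one of them.

Here $V=\log^+\|z\|$ and $\overline D=RK$. Let $\zeta_j$ be a vector of norm $1$ proportional to $(1,1/j,0,\ldots,0)$, and let $\lambda_j$ be a linear form of norm $1$ with $\lambda_j(\zeta_j)=1$. The polynomial
\[
G_j(z):=\lambda_j(z)^{j^3-j^2+1}\prod_{1\leq i\leq j^2,\ i\neq j}(z_2-z_1/i)
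\]
is homogeneous of degree $j^3$. It satisfies $\|G_j\|_K\leq C_0^{j^2}$ and $|G_j(\zeta_j)|\geq(c/j^2)^{j^2}$. So the series $f(z):=\sum_{j\geq1}(2C_0)^{-j^2}G_j(z/R)$ converges uniformly on $\overline D$. On the line through $\zeta_i$, only the terms with $j=i$ or $j^2<i$ survive. Hence
\[
f(w\zeta_i)=P_i(w)+a_iw^{i^3},\qquad\deg P_i\leq i^{3/2},\qquad|a_i|^{1/i^3}\to1/R.
\]
Given $n$, take the least $i$ with $i^3>n+i^{3/2}$, so that $i^3/n\to1$. Let $r=p/q$ with $p,q\in\poly_n$ and $q\neq0$ on $K$. If $\|f-r\|_K<|a_i|$, then by Rouch\'e's theorem $r(w\zeta_i)-P_i(w)$ has exactly $i^3$ zeros in the unit disk. This is impossible, since its numerator has degree at most $n+i^{3/2}$. Thus $\rho_{n,\infty}(f)\geq|a_i|$, and Theorem~BWS gives the matching upper bound. \qed

\section{Some Pluripotential Theory}
\label{sec:pt}

This section records the known results used above. Those given without a reference can be found in \cite{Kli}.

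\subsection{Extremal Functions}

One has $V=\sup\{u\in\lel:u\leq0\text{ on }K\}$, and $V-\log^+|z|$ is bounded. For $t>0$, the extremal function of $K_t$ is $(V-t)^+$. Letting the level increase to $t$, we see that
\begin{equation}
\label{eq:level}
u\in\lel,\quad u\leq0\text{ in }D_t\quad\Longrightarrow\quad u\leq(V-t)^+.
\end{equation}
In particular, every $P\in\poly_n$ satisfies the Bernstein--Walsh inequalities
\begin{equation}
\label{eq:bw}
|P|\leq\|P\|_Ke^{nV}\quad\text{and}\quad|P|\leq\|P\|_{D_t}e^{n(V-t)^+}.
\end{equation}
If $u$ is plurisubharmonic in $D_t$, then
\begin{equation}
\label{eq:two}
u\leq t\text{ in }D_t,\quad u\leq0\text{ on }K\quad\Longrightarrow\quad u\leq V\text{ in }D_t.
\end{equation}
Indeed, gluing $\max(u,V)$ in $D_t$ to $V$ outside gives a function in $\lel$.

A sequence of plurisubharmonic functions on a domain, locally bounded above, either tends to $-\infty$ locally uniformly or has a subsequence that converges in $L^1_{loc}$ to a plurisubharmonic $u$. Along that subsequence, Hartogs' lemma gives $\limsup\sup_E(u_n-\omega)\leq\sup_E(u-\omega)$ for compact $E$ and continuous $\omega$.

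\subsection{Polynomial Inequalities}

By \eqref{eq:holder},
\begin{equation}
\label{eq:dist}
\dist(K_s,\C^d\setminus D_t)\geq c(t-s)^{1/\kappa},\qquad0\leq s<t.
\end{equation}
Together with \eqref{eq:bw} and the mean value inequality, this shows that for fixed $A$ and large $n$,
\begin{equation}
\label{eq:nikol}
\|P\|_D\leq n^C\|P\|_{2,D_{L-2/n}}\leq n^C\|P\|_{2,D},\qquad P\in\poly_{An}.
\end{equation}
A ball is a set of the form $D$, so the same bound holds for balls. The Remez inequality of Brudnyi and Ganzburg \cite{BrG} states that if $B$ is a ball and $E\subset B$ has positive volume, then
\begin{equation}
\label{eq:remez}
\|P\|_B\leq\left(C|B|/|E|\right)^n\|P\|_E,\qquad P\in\poly_n,
\end{equation}
where $C$ depends only on the dimension.

\subsection{$L^2$-Estimates}

The first result is \cite[Thm.~4.4.2]{Hor}.

\begin{horm}
Let $\varphi$ be plurisubharmonic on $\C^d$, and let $v$ be a $\db$-closed $(0,1)$-form with $\int|v|^2e^{-\varphi}<\infty$. Then $\db u=v$ has a solution with $\int|u|^2e^{-\varphi}(1+|z|^2)^{-2}\leq\int|v|^2e^{-\varphi}$.
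\end{horm}

We used it together with the fact that an entire function $P$ with $\int|P|^2(1+|z|^2)^{-s}<\infty$ is a polynomial of degree less than $s-d$. The second result is the case of \cite[Thm.~1]{Sko} with $d$ generators and $\alpha=d/(d-1)$. For $d=1$ it is elementary.

\begin{skoda}
Let $\Omega\subset\C^d$ be pseudoconvex, let $Q=(Q_1,\ldots,Q_d)$ be a nonzero polynomial map, and let $h$ be holomorphic in $\Omega$ with $I:=\int_\Omega|h|^2|Q|^{-2d-2}<\infty$. Then $h=\sum Q_jh_j$, where the $h_j$ are holomorphic and $\sum_j\int_\Omega|h_j|^2|Q|^{-2d}\leq d\cdot I$.
\end{skoda}

\subsection{Relative Capacity}
\label{ss:cap}

The relative extremal function $u_E$ of a compact $E\subset D$ is the supremum of the plurisubharmonic $u\leq0$ in $D$ with $u\leq-1$ on $E$. By \eqref{eq:two} applied to $K_t$, we have $u_{K_t}=(V-t)^+/(L-t)-1$. If $E$ is $K$, $K_t$, or the union of $K_t$ and a closed ball, then $u_E$ is continuous and plurisubharmonic, tends to $0$ at $\partial D$, and has its Monge--Amp\`ere measure on $E$ \cite[Sec.~4.5]{Kli}. We put
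\[
\cp(E,D):=\int_E(dd^cu_E)^d=\int_D(-u_E)(dd^cu_E)^d.
\]
The Monge--Amp\`ere measures of $V$ and $(V-t)^+$ have mass $1$. So $\cp(K,D)=L^{-d}$ and $\cp(K_t,D)=(L-t)^{-d}$. If $B\subset D\setminus K_t$ is a closed ball, then
\begin{equation}
\label{eq:strict}
\cp(K_t\cup B,D)>(L-t)^{-d}.
\end{equation}
To see this, let $u_1:=u_{K_t\cup B}$ and $u_2:=u_{K_t}$, so that $u_1\leq u_2$. Integration by parts is valid for such functions \cite{Ceg}, and gives
\[
\int(-u_2)(dd^cu_1)^d=\int(-u_1)\,dd^cu_2\wedge(dd^cu_1)^{d-1}\geq\int(-u_2)\,dd^cu_2\wedge(dd^cu_1)^{d-1}.
\]
After $d$ such steps we find that
\[
\cp(K_t\cup B,D)\geq\int(u_2-u_1)(dd^cu_1)^d+\cp(K_t,D).
\]
If the last integral vanished, the domination principle \cite{BT} would give $u_1\geq u_2$ in $D$, which is false on $B$.

\subsection{Fekete Points}

Let $E$ be a non-pluripolar compact set and $\varphi$ a continuous function on $E$. Fekete points of degree $n$ with weight $\varphi$ are points $x_1,\ldots,x_{N_n}\in E$ that maximize $|\det(x_i^\alpha)_{|\alpha|\leq n}|\,e^{-n\sum\varphi(x_i)}$. When no weight is mentioned, $\varphi=0$. By maximality, their Lagrange polynomials $P_i\in\poly_n$ satisfy
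\begin{equation}
\label{eq:lagrange}
|P_i(z)|\leq e^{n(\varphi(z)-\varphi(x_i))},\qquad z\in E.
\end{equation}
Their distribution was found by Berman, Boucksom, and Witt Nystr\"om \cite[Thm.~A]{BBW}.

\begin{bbw}
The normalized counting measures of the Fekete points with weight $\varphi$ converge weak$^*$ to $(dd^cU)^d$, where $U$ is the upper semicontinuous regularization of $\sup\{u\in\lel:u\leq\varphi\text{ on }E\}$.
\end{bbw}

\end{document}
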